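\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title{A Folk Theorem for Repeated Games with Continuous Actions and Imperfect Monitoring}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Firms choose quantities and partners choose efforts from a continuum, but the folk theorem with imperfect public monitoring assumes finitely many actions. We show that the usual rank conditions do not imply the theorem when action sets are compact. We then prove it under local conditions, which the usual ones imply in finite games. The new conditions hold whenever the players observe a single strictly monotone aggregate of their actions with additive noise, whatever the distribution of the noise. As a result, the minmax folk theorem holds in the Green--Porter oligopoly with capacity constraints and in the repeated partnership with bounded efforts. We also obtain near efficiency in budget-balanced teams with noisy output and, for three or more players, a folk theorem with private monitoring and communication.

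\medskip
JEL Classifications: C72, C73, D82, L13
\end{abstract}

\pagebreak

\section{Introduction}

Much of the theory of repeated games with imperfect monitoring grew out of two models. In the oligopoly of Green and Porter \cite{gp}, firms choose quantities and observe only a noisy price. In the partnership of Radner \cite{r}, partners choose efforts and observe only a noisy joint output. The natural action set in both models is an interval. Yet the folk theorem of Fudenberg, Levine and Maskin \cite{flm} (henceforth FLM) concerns finite games. As far as we know, it has remained open whether the folk theorem holds in these models when actions are not confined to a grid.

There are reasons to doubt that it does. A small expansion by one firm moves the price exactly as a small expansion by another, which suggests that punishments must be collective and therefore wasteful. Nor can one simply pass to the limit from finite grids. Recovering a distribution of actions from a noisy signal is an ill-posed problem, so the rewards needed on a grid may explode as the grid is refined.

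In this paper, we study exact perfect public equilibria of repeated games with compact action sets and continuous payoffs. We use no public randomization and no mediator, and we make no assumption of differentiability or concavity.

We have two main results. The first (Theorem \ref{folk}) is a minmax folk theorem under two conditions on the monitoring structure, which we call \emph{local detectability} and \emph{local identifiability}. In finite games they follow from the full rank conditions of FLM. With a continuum of actions some change of hypothesis is unavoidable: Proposition \ref{counter} gives a game that satisfies the rank conditions of FLM and violates the folk theorem.

The second result (Theorem \ref{aggregate}) is that our conditions hold whenever actions are real numbers and the signal is a strictly monotone aggregate of the actions with additive or multiplicative noise. The noise distribution is arbitrary. Thus patient firms with finite capacities can approach any feasible and individually rational payoff in the Green--Porter model, provided the set of such payoffs has an interior. In the equilibria that we construct for efficient payoffs, a firm occasionally produces close to zero or close to capacity. This feature is essential. In a linear example, no pure perfect public equilibrium yields more than the Cournot joint profit, while mixed equilibria approach the monopoly profit (Proposition \ref{pure}).

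The main difficulty is to obtain exact equilibria. Transfers that approximately enforce a target profile can be very large, so even a slight adjustment by one player can destroy the incentives of another. We therefore do not enforce a prescribed profile. For each profile in a small convex set around the target, we find transfers that make it \emph{strictly} unprofitable to reach the edge of the set. Strictness lets us select these transfers continuously, and a fixed point then determines the transfers and the equilibrium together.

The dynamic part of our argument is the method of Abreu, Pearce and Stacchetti \cite{aps} and Fudenberg and Levine \cite{fl}. The literature on efficiency with noisy signals and continuous actions mostly takes a first-order approach in pure strategies. It finds inefficiency when there is a single aggregate, as in Porter \cite{p}, and efficiency when the players affect the signal in different ways, as in Williams and Radner \cite{wr}. Laclau and Tomala \cite{lt} characterize limit payoffs with compact action sets, but for deterministic signals and pure strategies. Sannikov and Skrzypacz \cite{ss} show that collusion breaks down as periods become short, and Rahman \cite{ra} restores it with a mediator. We keep the stage game fixed.\footnote{Radner, Myerson and Maskin \cite{rmm} give a partnership with uniformly inefficient equilibria. It has only two outputs, so the signal cannot identify the distribution of the aggregate.}

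Our conditions are closest to those of Kandori and Matsushima \cite{km} and McLean, Obara and Postlewaite \cite{mop} for finite games. Like them, we compare the effects of mixed deviations and obtain strict incentives by duality. The difference is that we require these comparisons to hold when the opponents are near the target, and not only at it. The idea of letting one player randomize on her extreme actions is due to Legros and Matthews \cite{lm}, who use it to obtain near efficiency in Holmstr\"om's \cite{h} team problem with deterministic output. There, some outputs prove who has deviated. With noise of full support no signal proves anything, and the known results on near efficiency use finite linear systems (see \cite{ag}). Corollary \ref{team} obtains the conclusion of Legros and Matthews with continuous efforts and arbitrary additive noise.

\section{Preliminaries}

\subsection{Repeated Games with Compact Action Sets}

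\textbf{Stage Game}

\vspace{3mm}

There are $n\geq 2$ players, indexed by $i\in N$. The action set $A_i$ is a compact metric space, and the expected payoff function $g:A\rightarrow\mathbb{R}^n$ is continuous on $A=\prod_iA_i$. When $a\in A$ is played, everyone observes a signal $y$ drawn from a distribution $p(\cdot|a)$ on a Polish space $Y$. We assume that $p(\cdot|a)$ is weakly continuous in $a$.

We identify each action with the point mass on it. We give $\Delta(A_i)$ the Kantorovich distance $d$, which metrizes weak convergence and has convex balls. The functions $g$ and $p$ are extended multilinearly to mixed profiles $\alpha\in\mathcal{A}=\prod_i\Delta(A_i)$, and to finite signed measures. Let $C_b(Y)$ be the space of bounded continuous functions on $Y$. For $\varphi\in C_b(Y)$, the expectation $E[\varphi|\alpha]$ is continuous in $\alpha$.

Let $V$ be the convex hull of $g(A)$ and let $\underline{v}_i=\min_{\alpha_{-i}}\max_{a_i}g_i(a_i,\alpha_{-i})$ be the mixed minmax payoff. We write $V^*=\{v\in V: v_i\geq\underline{v}_i\ \forall i\}$.

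\vspace{3mm}

\noindent\textbf{Repeated Game}

\vspace{3mm}

Each player observes only her own actions and the public signals, and maximizes $(1-\delta)E\sum_{t\geq1}\delta^{t-1}g_i(a^t)$. Strategies are Borel measurable. A strategy is public if it depends only on past signals. A perfect public equilibrium (PPE) is a profile of public strategies that induces a Nash equilibrium after every public history. Let $E(\delta)$ be the set of PPE payoffs. We say that \emph{the folk theorem holds} if every compact subset of $\inte V^*$ is contained in $E(\delta)$ for all $\delta$ sufficiently close to $1$.

\subsection{Aggregate Monitoring}

\begin{definition}[Aggregate monitoring]
Monitoring is aggregate if each $A_i$ is a compact subset of $\mathbb{R}$ and $p(\cdot|a)=\pi(\cdot|f(a))$, where
\begin{enumerate}
\item $f:A\rightarrow\mathbb{R}$ is continuous and, for each $i$, is either strictly increasing or strictly decreasing in $a_i$;
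\item $\pi$ is a weakly continuous kernel from $f(A)$ to $Y$, and $\int\pi(\cdot|z)\nu(dz)\neq0$ for every nonzero finite signed measure $\nu$ on $f(A)$.
\end{enumerate}
\end{definition}

The second requirement says that the distribution of the signal determines the distribution of the aggregate. It is automatic in the usual specifications.

\begin{lemma}\label{noise}
The second requirement holds if $y=f(a)+\theta$, where $\theta$ is any real random variable independent of the actions. It also holds if $y=\theta f(a)$ with $f>0$ and $\theta>0$.
\end{lemma}

\begin{proof}
Weak continuity is clear. Suppose that the convolution of $\nu$ with the law of $\theta$ is zero. The characteristic function of $\theta$ is nonzero near the origin, so the Fourier transform of $\nu$ vanishes there. This transform is entire because $\nu$ has compact support. Hence $\nu=0$. For the second statement, take logarithms.
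\end{proof}

The Green--Porter model with capacities is the case $A_i=[0,\overline{a}_i]$ and $f(a)=P(\sum_ia_i)$, where the inverse demand $P$ is continuous and strictly decreasing on the feasible range. In a partnership, $f$ is the production function.

\section{Characterization of the Limit Payoff Set}

A \emph{transfer} is a bounded Borel function $x:Y\rightarrow\mathbb{R}^n$. Let
\[
u^x(\alpha)=g(\alpha)+E[x|\alpha].
\]
We say that $x$ \emph{enforces} $\alpha$ if $\alpha$ is a Nash equilibrium of the static game with payoffs $u^x$. For each unit vector $\lambda\in\mathbb{R}^n$, consider the program of Fudenberg and Levine \cite{fl}:
\[
k(\lambda)=\sup\left\{\lambda\cdot u^x(\alpha):\ x\text{ enforces }\alpha,\ \ \lambda\cdot x(y)\leq0\ \ \forall y\in Y\right\}.
\]
The program is feasible, since the stage game has a mixed equilibrium \cite{g}. Let $Q=\{v:\lambda\cdot v\leq k(\lambda)\ \forall\lambda\}$. The characterization in \cite{fl} carries over to our setting with only routine changes.

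\begin{theorem}\label{limit}
For every $\delta$, $E(\delta)\subseteq Q$. Every compact subset of $\inte Q$ is contained in $E(\delta)$ for all $\delta$ sufficiently close to $1$.
\end{theorem}

The proof is in the Appendix. The work lies in computing $Q$.

\section{The Folk Theorem}

Fix a \emph{target} profile $\beta\in\mathcal{A}$. For $\rho>0$, let $K_i(\beta,\rho)$ be the set of $\alpha_i\in\Delta(A_i)$ such that
\[
d(\alpha_i,\beta_i)\leq\rho\quad\text{and}\quad\dist(a_i,\supp\beta_i)\leq\rho\ \ \text{for all }a_i\in\supp\alpha_i.
\]
This set is compact and convex. Let $K(\beta,\rho)=\prod_iK_i(\beta,\rho)$. For $\mu_i\in\Delta(A_i)$, define the signed measure
\[
D_i(\mu_i;\alpha)=p(\cdot|\mu_i,\alpha_{-i})-p(\cdot|\beta_i,\alpha_{-i}).
\]
It is the effect on the signal when player $i$ switches from her target to $\mu_i$ while the others play $\alpha_{-i}$.

\begin{definition}[Local detectability]
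A profile $\beta$ is locally detectable if there is $\rho>0$ such that $D_i(\mu_i;\alpha)\neq0$ for all $\alpha\in K(\beta,\rho)$, all $i$ and all $\mu_i\neq\beta_i$.
\end{definition}

The second condition asks that departures from the target by two different players never look alike.

\begin{definition}[Local identifiability]
A profile $\beta$ is locally identifiable for the pair $(i,j)$ if there is $\rho>0$ such that $D_i(\mu_i;\alpha)$ and $D_j(\mu_j;\alpha)$ are linearly independent for all $\alpha\in K(\beta,\rho)$, all $\mu_i\neq\beta_i$ and all $\mu_j\neq\beta_j$.
\end{definition}

\begin{theorem}\label{folk}
Suppose that the following conditions hold.
\begin{itemize}
\item[(C1)] For each $i$, there is a dense set of $\beta_{-i}$ such that $(a_i,\beta_{-i})$ is locally detectable for every $a_i\in A_i$.
\item[(C2)] For each pair $i\neq j$, every pure profile is a limit of profiles that are both locally detectable and locally identifiable for $(i,j)$.
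\end{itemize}
Then $Q=V^*$, and the folk theorem holds.
\end{theorem}

To compare this with FLM, say that $\alpha$ has \emph{individual full rank} if, for each $i$, the map $\nu_i\mapsto p(\cdot|\nu_i,\alpha_{-i})$ is injective on signed measures. Say that it has \emph{pairwise full rank} for $(i,j)$ if $p(\cdot|\nu_i,\alpha_{-i})+p(\cdot|\nu_j,\alpha_{-j})\neq0$ whenever $\nu_i$ and $\nu_j$ have total mass zero and are not both zero. In finite games these are the conditions of FLM. They prove the folk theorem when every pure profile has individual full rank and each pair of players has some profile with pairwise full rank.

In a finite game, each rank condition says that some minor, which is a polynomial in the mixing probabilities, is nonzero. If it holds at one profile, it therefore holds on an open dense set. The same is true when one player's action is held fixed. So the assumptions of FLM imply (C1) and (C2), and Theorem \ref{folk} contains their result.

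The proof of Theorem \ref{folk} takes four lemmas. Fix a target $\beta$ and positive radii $\rho_1,\dots,\rho_n$, and let $K=\prod_\ell K_\ell(\beta,\rho_\ell)$. Let
\[
O_\ell=\{a_\ell\in A_\ell:\dist(a_\ell,\supp\beta_\ell)\geq\rho_\ell\},
\]
which is compact and possibly empty. For $\alpha\in K$, let $T_\ell(\alpha)=O_\ell\cup\{\alpha_\ell\}$ if $d(\alpha_\ell,\beta_\ell)=\rho_\ell$, and let $T_\ell(\alpha)=O_\ell$ otherwise. We call a transfer $x$ \emph{strict at} $\alpha$ if
\begin{equation}\label{strict}
u^x_\ell(\mu_\ell,\alpha_{-\ell})<u^x_\ell(\beta_\ell,\alpha_{-\ell})\qquad\forall\mu_\ell\in T_\ell(\alpha),\ \forall\ell\in N.
\end{equation}
This does not require $\alpha$ to be an equilibrium, and it places no bound on the size of $x$. The first lemma shows that it nevertheless leads to exact enforcement.

\begin{lemma}\label{fixed}
Let $X\subseteq C_b(Y)^n$ be convex. Suppose that for each $\alpha\in K$ some $x\in X$ is strict at $\alpha$. Then some $x\in X$ enforces some $\alpha\in K$.
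\end{lemma}

\begin{proof}
For a fixed $x\in X$, the set of profiles at which $x$ is strict is open in $K$. Indeed, the inequalities for $\mu_\ell\in O_\ell$ define an open set because $O_\ell$ is compact. The remaining inequality fails exactly on the closed set where $d(\alpha_\ell,\beta_\ell)=\rho_\ell$ and $u^x_\ell(\alpha)\geq u^x_\ell(\beta_\ell,\alpha_{-\ell})$.

Since $K$ is compact, finitely many of these open sets cover it. Let $x^1,\dots,x^m$ be the corresponding transfers, and let $\psi_1,\dots,\psi_m$ be a continuous partition of unity subordinate to the cover. Put $x(\alpha)=\sum_h\psi_h(\alpha)x^h\in X$. Since $u^x$ is affine in $x$, the transfer $x(\alpha)$ is strict at $\alpha$.

The function $u_\ell^{x(\alpha)}(\mu_\ell,\alpha_{-\ell})$ is continuous in $(\mu_\ell,\alpha)$ and affine in $\mu_\ell$. By the Fan--Glicksberg theorem \cite{f,g}, the correspondence
\[
\alpha\ \mapsto\ \prod_\ell\ \arg\max_{\mu_\ell\in K_\ell(\beta,\rho_\ell)}u_\ell^{x(\alpha)}(\mu_\ell,\alpha_{-\ell})
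\]
has a fixed point $\alpha\in K$. Let $x=x(\alpha)$. Since $\beta_\ell$ is feasible in this maximization,
\begin{equation}\label{better}
u^x_\ell(\beta_\ell,\alpha_{-\ell})\leq u^x_\ell(\alpha).
\end{equation}
By (\ref{strict}), this forces $d(\alpha_\ell,\beta_\ell)<\rho_\ell$.

Now take any action $a_\ell$. If $a_\ell\in O_\ell$, it is unprofitable by (\ref{strict}) and (\ref{better}). Otherwise $(1-t)\alpha_\ell+ta_\ell$, the mixture of the two measures, lies in $K_\ell(\beta,\rho_\ell)$ for small $t>0$. Optimality of $\alpha_\ell$ and linearity then give $u^x_\ell(a_\ell,\alpha_{-\ell})\leq u^x_\ell(\alpha)$. So $x$ enforces $\alpha$.
\end{proof}

The next lemma supplies the strict inequalities.

\begin{lemma}\label{separate}
Fix $\alpha\in K$, and suppose that $D_\ell(\mu_\ell;\alpha)\neq0$ for all $\ell$ and all $\mu_\ell\neq\beta_\ell$.
\begin{enumerate}
\item For each $\ell$, there is $\varphi_\ell\in C_b(Y)$ such that $\int\varphi_\ell\,dD_\ell(\mu_\ell;\alpha)\leq-1$ for all $\mu_\ell\in T_\ell(\alpha)$.
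\item Suppose also that $D_i(\mu_i;\alpha)$ and $D_j(\mu_j;\alpha)$ are linearly independent whenever $\mu_i\neq\beta_i$ and $\mu_j\neq\beta_j$. For any nonzero numbers $b_i$ and $b_j$, there is $\varphi\in C_b(Y)$ such that $b_\ell\int\varphi\,dD_\ell(\mu_\ell;\alpha)\leq-1$ for $\ell\in\{i,j\}$ and all $\mu_\ell\in T_\ell(\alpha)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The closed convex hull of $T_\ell(\alpha)$ consists of mixtures of a measure on $O_\ell$ with, when $d(\alpha_\ell,\beta_\ell)=\rho_\ell$, the measure $\alpha_\ell$. It does not contain $\beta_\ell$. This is because $\beta_\ell(O_\ell)=0$, and $\alpha_\ell\neq\beta_\ell$ whenever $\alpha_\ell$ is included.

Let $\mathcal{D}_\ell$ be the image of this hull under $D_\ell(\cdot;\alpha)$. Give the finite signed measures on $Y$ the weak topology induced by $C_b(Y)$. This is a Hausdorff locally convex space with dual $C_b(Y)$. The set $\mathcal{D}_\ell$ is compact and convex and does not contain $0$. If it is empty, any function will do. Otherwise, strictly separating it from $0$ and rescaling gives part 1.

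For part 2, the convex hull of $b_i\mathcal{D}_i\cup b_j\mathcal{D}_j$ is compact. It does not contain $0$, by linear independence and because neither set contains $0$. Separate it from $0$ in the same way.
\end{proof}

We first apply these lemmas to directions with at least two nonzero coordinates.

\begin{lemma}\label{regular}
Let $i\neq j$ and $\lambda_i\lambda_j\neq0$. Suppose that $\beta$ is locally detectable and locally identifiable for $(i,j)$. Then, for every $\varepsilon>0$, there is $x\in C_b(Y)^n$ with $\lambda\cdot x\equiv0$ that enforces some $\alpha\in K(\beta,\varepsilon)$.
\end{lemma}

\begin{proof}
Take all radii equal to some $\rho\leq\varepsilon$ for which both local conditions hold, and let $X=\{x\in C_b(Y)^n:\lambda\cdot x\equiv0\}$. Given $\alpha\in K$, take $\varphi_\ell$ and $\varphi$ from Lemma \ref{separate} with $(b_i,b_j)=(\lambda_j,-\lambda_i)$. Define
\begin{align}
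x_\ell&=M\varphi_\ell\quad(\ell\neq i,j),\qquad x_j=-M'\lambda_i\varphi,\nonumber\\
x_i&=M'\lambda_j\varphi-\frac{1}{\lambda_i}\sum_{\ell\neq i,j}\lambda_\ell x_\ell.\label{transfers}
\end{align}
Then $x\in X$. If $M>2\|g\|_\infty$, then (\ref{strict}) holds for $\ell\neq i,j$. Given $M$, it also holds for $i$ and $j$ when $M'$ is large. Lemma \ref{fixed} completes the proof.
\end{proof}

In a coordinate direction, the transfer to one player must be small, while the others are unrestricted.

\begin{lemma}\label{coordinate}
Suppose that $\beta=(a_i,\beta_{-i})$ is locally detectable and that $a_i$ is a best response to $\beta_{-i}$ in the stage game. Then, for every $\varepsilon>0$, there is $x\in C_b(Y)^n$ with $|x_i|\leq\varepsilon$ that enforces some $\alpha\in K(\beta,\varepsilon)$.
\end{lemma}

\begin{proof}
Choose $\rho\leq\varepsilon$ for which local detectability holds, and set $\rho_i=\rho$. Apply part 1 of Lemma \ref{separate} to player $i$ at $\alpha=\beta$. Let $\overline{x}_i$ be a positive multiple of the resulting $\varphi_i$ with $|\overline{x}_i|\leq\varepsilon$. Since $a_i$ is a best response,
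\begin{equation}\label{own}
g_i(a_i',\alpha_{-i})+E[\overline{x}_i|a_i',\alpha_{-i}]<g_i(a_i,\alpha_{-i})+E[\overline{x}_i|a_i,\alpha_{-i}]\qquad\forall a_i'\in O_i
\end{equation}
holds at $\alpha_{-i}=\beta_{-i}$. Since $O_i$ is compact, we can choose the other radii $\rho_\ell\leq\rho$ so small that (\ref{own}) holds for all $\alpha\in K$.

If $\alpha\in K$ and $d(\alpha_i,a_i)=\rho$, then $\alpha_i$ is carried by $O_i$. The reason is that $d(\alpha_i,a_i)$ is the expected distance to $a_i$, and this distance is at most $\rho$ on the support. So (\ref{own}) gives all of the inequalities (\ref{strict}) for player $i$. For $\ell\neq i$, they hold with $x_\ell=M\varphi_\ell$, where $M>2\|g\|_\infty$ and $\varphi_\ell$ is obtained from Lemma \ref{separate} at $\alpha$. Apply Lemma \ref{fixed} to $X=\{x\in C_b(Y)^n:x_i=\overline{x}_i\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{folk}]
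Let $e^i$ be the $i$th coordinate vector. We always have $k(\lambda)\leq\max_a\lambda\cdot g(a)$. Also $k(-e^i)\leq-\underline{v}_i$, because a player who receives $x_i\geq0$ can secure $\underline{v}_i$. Hence $Q\subseteq V^*$.

Suppose that $\lambda_i\lambda_j\neq0$ for some $i\neq j$. By (C2) and Lemma \ref{regular}, profiles arbitrarily close to a maximizer of $\lambda\cdot g$ are enforced with $\lambda\cdot x\equiv0$. So $k(\lambda)=\max_a\lambda\cdot g(a)$.

Next, the continuous function $\beta_{-i}\mapsto\max_{a_i}g_i(a_i,\beta_{-i})$ has maximum $\max_ag_i(a)$ and minimum $\underline{v}_i$. By (C1), both values can be approached by profiles to which Lemma \ref{coordinate} applies. Adding $-\varepsilon$ or $\varepsilon$ to $x_i$ gives it the required sign and does not affect incentives. Letting $\varepsilon\rightarrow0$, we get $k(e^i)=\max_ag_i(a)$ and $k(-e^i)=-\underline{v}_i$.

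Therefore $Q=V^*$, and Theorem \ref{limit} gives the folk theorem.
\end{proof}

\section{The Folk Theorem with Aggregate Monitoring}

\begin{theorem}\label{aggregate}
Aggregate monitoring satisfies (C1) and (C2). Hence the folk theorem holds for every continuous payoff function $g$.
\end{theorem}

Replacing $a_i$ by $-a_i$ where necessary, we assume that $f$ is strictly increasing in every coordinate. Let $L(\alpha)$ be the law of $f(a)$ under $\alpha$, extended multilinearly to finite measures. A linear relation holds among signal distributions if and only if it holds among the corresponding laws $L$. So we may work with $L$ in place of $p$.

\begin{lemma}\label{detect}
Every finitely supported profile is locally detectable.
\end{lemma}

\begin{proof}
Fix $i$ and any $\alpha_{-i}$. Let $S(s,z)$ be the probability that $f(s,a_{-i})>z$, and let $m(s)$ be the maximum of $f(s,\cdot)$ on $\supp\alpha_{-i}$. Then $S$ is nondecreasing in $s$, the function $m$ is strictly increasing, and $S(s,z)>0$ if and only if $z<m(s)$.

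Let $\sigma$ and $\tau$ be finite nonnegative measures on $A_i$, with $\sigma$ finitely supported. It suffices to show that $\sigma=\tau$ whenever
\begin{equation}\label{tails}
\int S(s,z)\,\sigma(ds)=\int S(s,z)\,\tau(ds)\qquad\forall z.
\end{equation}
We use induction on the number of atoms of $\sigma$. If $\sigma=0$, a very negative $z$ gives $\tau=0$.

Otherwise, let $t$ be the largest atom of $\sigma$. At $z=m(t)$ the left side of (\ref{tails}) is zero, so $\tau$ has no mass above $t$. Now divide (\ref{tails}) by $S(t,z)$ and let $z$ increase to $m(t)$. For $s<t$, the ratio $S(s,z)/S(t,z)$ is at most $1$ and is eventually $0$. By dominated convergence, $\sigma(\{t\})=\tau(\{t\})$. Remove this common atom and apply the induction hypothesis.
\end{proof}

We turn to identifiability. Suppose that player 1 sometimes takes her highest action and sometimes her lowest. She cannot imitate an increase by player 2 on the first occasion, and she cannot imitate a decrease on the second. The next lemma shows that this argument survives when all of the players are only near their targets.

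\begin{lemma}\label{identify}
Suppose that $\beta_1$ has a finite support $F$ containing $\underline{s}=\min A_1$ and $\overline{s}=\max A_1$, and that $\beta_\ell$ is a pure action $a^*_\ell$ for each $\ell\neq1$. Then $\beta$ is locally identifiable for $(1,2)$.
\end{lemma}

\begin{proof}
We may assume $\underline{s}<\overline{s}$, since otherwise there is no $\mu_1\neq\beta_1$. We use the maximum norm on $A$.

The numbers $z_s=f(s,a^*_{-1})$, $s\in F$, are distinct. Choose compact intervals $I_s$ with $z_s\in\inte I_s$ whose mutual distances exceed some $\gamma>0$. Then choose $r>0$ such that
\begin{itemize}
\item[(a)] $f(a)\in I_s$ whenever $\|a-(s,a^*_{-1})\|\leq r$;
\item[(b)] $|f(a)-f(a')|<\gamma$ whenever $\|a-a'\|\leq2r$.
\end{itemize}
For $\rho\leq r$, let $B=\{a_{-1}\in A_{-1}:\|a_{-1}-a^*_{-1}\|\leq\rho\}$, and let $J$ be the smallest interval containing $f(A_1\times B)$. Choose $\rho>0$ so small that
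\begin{itemize}
\item[(c)] $f(a)\notin J$ whenever $|a_\ell-a^*_\ell|\leq\rho$ for all $\ell\geq3$ and either $a_1\geq\overline{s}-\rho$ and $a_2\geq a_2^*+r$, or $a_1\leq\underline{s}+\rho$ and $a_2\leq a_2^*-r$;
\item[(d)] every $\alpha_1\in K_1(\beta,\rho)$ gives positive probability to $[s-\rho,s+\rho]$ for each $s\in F$.
\end{itemize}
Property (c) holds at $\rho=0$, where $J=[z_{\underline{s}},z_{\overline{s}}]$, by strict monotonicity. By compactness it holds for small $\rho$. Property (d) holds for small $\rho$ because $\alpha_1$ is carried by these intervals and is close to $\beta_1$.

Suppose that identifiability fails at some $\alpha\in K(\beta,\rho)$, $\mu_1\neq\beta_1$ and $\mu_2\neq\beta_2$. By the proof of Lemma \ref{detect}, both $D_1(\mu_1;\alpha)$ and $D_2(\mu_2;\alpha)$ are nonzero. So there is $c\neq0$ with
\begin{equation}\label{relation}
L(\mu_1,\alpha_{-1})-L(\beta_1,\alpha_{-1})=c\left[L(\mu_2,\alpha_{-2})-L(a_2^*,\alpha_{-2})\right].
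\end{equation}

\emph{Step 1: $\mu_2$ is carried by $[a_2^*-r,a_2^*+r]$.} The three laws in (\ref{relation}) other than $L(\mu_2,\alpha_{-2})$ are carried by $J$. Hence so is $L(\mu_2,\alpha_{-2})$. The claim follows from (c) and (d).

\emph{Step 2: the relation splits over the intervals $I_s$.} By Step 1 and (a), the three laws other than $L(\mu_1,\alpha_{-1})$ are carried by $\bigcup_sI_s$. Hence so is $L(\mu_1,\alpha_{-1})$. By (b), for each $a_1$ the set $f(\{a_1\}\times B)$ meets at most one $I_s$. Let $\mu_1^s$ be the restriction of $\mu_1$ to the closed set of $a_1$ for which it meets $I_s$. Then the restriction of $L(\mu_1,\alpha_{-1})$ to $I_s$ is $L(\mu_1^s,\alpha_{-1})$.

Let $\alpha_1^s$ be the restriction of $\alpha_1$ to $[s-\rho,s+\rho]$, which is nonzero by (d). Restricting (\ref{relation}) to $I_s$ gives
\begin{equation}\label{split}
L(\mu_1^s,\alpha_{-1})-\beta_1(\{s\})L(s,\alpha_{-1})=c\,G_s,
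\end{equation}
where $G_s=L(\alpha_1^s,\mu_2,\alpha_{-12})-L(\alpha_1^s,a_2^*,\alpha_{-12})$ and $\alpha_{-12}$ denotes the actions of the players $\ell\geq3$. Since $G_s$ has total mass zero, $\mu_1^s$ has total mass $\beta_1(\{s\})$.

\emph{Step 3: the two extreme actions give opposite inequalities.} No action of player 1 is above $\overline{s}$ or below $\underline{s}$. So (\ref{split}), the equality of masses and the monotonicity of $f$ imply
\[
c\,G_{\overline{s}}((z,\infty))\leq0\leq c\,G_{\underline{s}}((z,\infty))\qquad\forall z.
\]
Whatever the sign of $c$, there are thus $s,s'\in\{\underline{s},\overline{s}\}$ such that $G_s((z,\infty))\leq0\leq G_{s'}((z,\infty))$ for all $z$.

Suppose that $\mu_2$ has mass above $a_2^*$. Let $z$ be the largest point in the support of $L(\alpha_1^s,a_2^*,\alpha_{-12})$. By strict monotonicity and continuity, $L(\alpha_1^s,\mu_2,\alpha_{-12})$ has mass above $z$. So $G_s((z,\infty))>0$, a contradiction.

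Suppose instead that $\mu_2$ has mass below $a_2^*$. Take $z$ slightly below the smallest point in the support of $L(\alpha_1^{s'},a_2^*,\alpha_{-12})$. The same reasoning gives $G_{s'}((z,\infty))<0$, again a contradiction.

Therefore $\mu_2$ is the point mass on $a_2^*$, contrary to $\mu_2\neq\beta_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{aggregate}]
Finitely supported profiles are dense, so Lemma \ref{detect} gives (C1). For (C2), fix $a^*\in A$ and a pair $(i,j)$. Let player $i$ put probability $\varepsilon$ on each of $\min A_i$ and $\max A_i$, and the remaining probability on $a_i^*$. Let the others play $a^*_{-i}$. Lemmas \ref{detect} and \ref{identify} apply to this profile, and it converges to $a^*$ as $\varepsilon\rightarrow0$.
\end{proof}

The same argument settles the static team problem.

\begin{corollary}\label{team}
Suppose that $n\geq2$ risk-neutral partners choose efforts from compact sets $A_i\subset\mathbb{R}$ at continuous costs $c_i(a_i)$. Output is $y=f(a)+\theta$, where $f$ is continuous and strictly increasing in each effort, and $\theta$ is any independent noise with mean zero. For every $\varepsilon>0$, there is a continuous sharing rule with $\sum_is_i(y)=y$ for all $y$ that has a Nash equilibrium whose expected surplus is within $\varepsilon$ of the first best.
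\end{corollary}

\begin{proof}
Let $g_i=f/n-c_i$, and let $\lambda$ have equal positive coordinates. By Theorem \ref{aggregate} and Lemma \ref{regular}, some $x\in C_b(\mathbb{R})^n$ with $\sum_ix_i\equiv0$ enforces a profile as close as we like to an efficient one. Put $s_i(y)=y/n+x_i(y)$.
\end{proof}

\section{Discussion}

\textbf{The Usual Rank Conditions Are Not Enough}

\vspace{2mm}

In a finite game, pairwise full rank at one profile implies pairwise full rank almost everywhere. With a continuum of actions this step fails, and so does the conclusion.

\begin{proposition}\label{counter}
There is a two-player game with compact action sets and continuous payoffs in which every pure profile has individual full rank and some profile has pairwise full rank, but the folk theorem fails.
\end{proposition}

\begin{proof}
Let $A_1=Y=\mathbb{R}/2\pi\mathbb{Z}$ and $A_2=\{0,1\}$. With $h(a_1)=(1-\cos a_1)/2$, let
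\[
g_1=h(a_1)-2a_2,\qquad g_2=a_2-2h(a_1).
\]
Both minmax payoffs are $-1$, and $(-\varepsilon,-\varepsilon)\in\inte V^*$ for small $\varepsilon>0$. With probability $1/2$ the signal is uniform. Otherwise it is $a_1+a_2\theta$, where $\theta$ has Fourier coefficients $r_m=5^{-|m|}$. The density of $\theta$ relative to the uniform distribution is at most $\sum_mr_m=3/2$.

At a pure profile, player 1's map is injective because no $r_m$ is zero. Player 2's map is injective because $p(\cdot|a_1,0)$ has an atom and $p(\cdot|a_1,1)$ has none. At $(a_1,1)$, every measure that player 1 can induce is atomless, so this profile has pairwise full rank.

Suppose that $x$ enforces $\alpha$ and that $b=-x_1-x_2\geq0$. Let $t=\alpha_2(\{1\})$ and $s=t+E[h|\alpha_1]$. The sum of the payoffs $u^x_i(\alpha)$ is $-s-E[b|\alpha]$. We show that it is at most $-1/2$. This is clear if $t\geq1/2$, so let $t<1/2$.

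The numbers $r_m/(1-t+tr_m)$ equal $1$ at $m=0$ and sum to at most $1$ over $m\neq0$. They are therefore the Fourier coefficients of a probability measure $\kappa$. Comparing Fourier coefficients shows that player 1's deviation to the convolution $\alpha_1*\kappa$ induces the same signal distribution $p'$ as player 2's deviation to $a_2=1$. The stage gains from these deviations are at least $-E[h|\alpha_1]$ and $1-t$, respectively. Adding the two incentive constraints gives
\[
1-s\leq\int b\,dp'-E[b|\alpha].
\]
The density of $p'$ is at most $5/4$, while $p(\cdot|\alpha)$ dominates one half of the uniform distribution. So the right side is at most $\frac32E[b|\alpha]$. Hence $-s-E[b|\alpha]\leq-s-\frac23(1-s)\leq-\frac23$.

By Theorem \ref{limit}, every PPE has $v_1+v_2\leq-1/2$.
\end{proof}

\noindent\textbf{The Role of Mixed Actions}

\vspace{2mm}

Consider a linear Cournot market with $A_i=[0,\overline{a}]$ and $\overline{a}\geq1$. Total output is $z=\sum_ia_i$, and the price net of unit cost is $y=1-z+\theta$. Thus $g_i=a_i(1-z)$. Let $\theta$ be logistic with mean zero and scale $\tau\geq1/8$. Here $V^*=\{v\geq0:\sum_iv_i\leq1/4\}$, so by Theorem \ref{aggregate} patient firms can approach the monopoly profit $1/4$. The next result uses the first-order reasoning of \cite{h,p} to show that they cannot collude at all unless some firm randomizes and produces at capacity with positive probability.

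\begin{proposition}\label{pure}
Consider a PPE of this game in which, at each public history, either the action profile is pure or no firm has an atom at $\overline{a}$. For every $\delta$, its joint profit is at most the Cournot joint profit $n/(n+1)^2$.
\end{proposition}

\begin{proof}
The upper bound in Theorem \ref{limit} uses only the profiles that the equilibrium prescribes. So suppose that $x$ enforces such a profile $\alpha$ and that $b=-\sum_ix_i\geq0$. We must bound $\sum_iu_i^x(\alpha)$. If $\alpha$ is pure and some firm produces $\overline{a}$, this sum is at most $z(1-z)\leq0$.

Otherwise no firm has an atom at $\overline{a}$. Let $\psi$ be the density of $\theta$, so that $|\psi'|\leq\psi/\tau$. Expected transfers are continuously differentiable in $z$, and $R(z)=\int b(y)\psi(y-1+z)dy$ satisfies $|R'|\leq R/\tau$. At $\alpha_i$-almost every action, the derivative of firm $i$'s payoff is nonpositive. Let $m=E[z|\alpha]$. Integrating these inequalities and summing over $i$ gives
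\[
n-(n+1)m\leq E[R'(z)|\alpha]\leq E[b|\alpha]/\tau.
\]
By Jensen's inequality,
\[
\sum_iu_i^x(\alpha)\leq m(1-m)-\tau\max\{0,\,n-(n+1)m\}.
\]
The right side is decreasing for $m\geq n/(n+1)$. It is increasing for smaller $m$, because $\tau\geq1/8\geq(n-1)/(n+1)^2$. Its maximum is therefore $n/(n+1)^2$.
\end{proof}

\noindent\textbf{Private Monitoring and Communication}

\vspace{2mm}

Our argument also covers Stigler's \cite{s} model of secret price cuts. Let each $A_i\subset\mathbb{R}$ be compact, and suppose that player $\ell$ privately observes $y_\ell=f_\ell(a)+\theta_\ell$. Each $f_\ell$ is continuous and strictly monotone in each coordinate. For example, $a$ may be a vector of prices and $y_\ell$ the sales of firm $\ell$. The vector $(\theta_1,\dots,\theta_n)$ is independent over time and has an arbitrary fixed joint distribution. At the end of each period, the players simultaneously send public messages in $\mathbb{R}$.

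Kandori and Matsushima \cite{km} and Compte \cite{c} treat finite games of this kind. We borrow their device of making each player's continuation payoff independent of her own message.

\begin{proposition}
Let $n\geq3$. For $\delta$ close to $1$, every payoff in a given compact subset of $\inte V^*$ is achieved by strategies that are optimal after every history, in which messages are truthful and actions depend only on past messages.
\end{proposition}

\begin{proof}
Treat $y=(y_1,\dots,y_n)$ as a public signal. Each coordinate alone is an aggregate monitoring structure, and Lemmas \ref{detect} and \ref{identify} apply to every coordinate at the same targets. So each function in Lemma \ref{separate} can be taken to depend on any single coordinate that we choose.

In Lemma \ref{regular}, let each $\varphi_\ell$ with $\ell\neq i,j$ depend on $y_j$, and let $\varphi$ depend on the signal of a player other than $i$ and $j$. By (\ref{transfers}), no player's transfer then depends on her own signal. In Lemma \ref{coordinate}, let each $\varphi_\ell$ depend on the signal of a player other than $\ell$. The requirement that $x_\ell$ not depend on $y_\ell$ is linear, so it can be added to the definition of $X$ in both lemmas. Hence the values $k(\lambda)$ in the proof of Theorem \ref{folk} are approached with transfers of this kind.

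Carry out the construction in the Appendix with these transfers, using messages in place of signals. Player $\ell$'s continuation payoff does not depend on her message. So truthful reporting is optimal after any action and any signal, and (\ref{identity}) continues to hold for her payoff whatever she reports.
\end{proof}

We do not know whether this proposition holds for two players. More generally, our conditions are sufficient rather than necessary, they rely on compact action sets, and our proofs give no estimate of the required discount factor.

\section*{Appendix}

\textbf{Proof of Theorem \ref{limit}}

\vspace{2mm}

\begin{proof}
Fix a PPE and a unit vector $\lambda$. Let $v(h)$ be the continuation payoff and $\alpha(h)$ the action profile at the public history $h$, and let $S=\sup_h\lambda\cdot v(h)$. The transfer $x(y)=\frac{\delta}{1-\delta}(v(h,y)-S\lambda)$ enforces $\alpha(h)$ and satisfies $\lambda\cdot x\leq0$. Moreover,
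\[
\lambda\cdot v(h)=(1-\delta)\lambda\cdot u^x(\alpha(h))+\delta S\leq(1-\delta)k(\lambda)+\delta S.
\]
Taking the supremum over $h$ gives $S\leq k(\lambda)$. So $E(\delta)\subseteq Q$.

For the second statement, let $P\subset\inte Q$ be nonempty and compact. Since $Q$ is convex, we may take $P$ to be convex. As in \cite{mop}, we thicken it by a ball: choose $r>0$ such that $W=\{v:\dist(v,P)\leq r\}\subset\inte Q$. Let $q(v)$ be the point of $P$ nearest to $v$, which is continuous in $v$.

Fix $\overline{v}\in W$. If $\dist(\overline{v},P)<r$, let $\alpha$ be a stage equilibrium and let $x=0$. Otherwise let $\lambda=(\overline{v}-q(\overline{v}))/r$. Since $\overline{v}\in\inte Q$, we have $k(\lambda)>\lambda\cdot\overline{v}$. So some $x$ with $\lambda\cdot x\leq0$ enforces some $\alpha$ with $\lambda\cdot u^x(\alpha)>\lambda\cdot\overline{v}$. In either case, put $t=(1-\delta)/\delta$ and define
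\[
\xi(v,y)=x(y)-u^x(\alpha)+v,\qquad w(v,y)=v+t\,\xi(v,y).
\]
The function $\xi$ is bounded on $W\times Y$.

We claim that $w(v,y)\in W$ for all $y$, all $v\in W$ in a fixed neighborhood of $\overline{v}$, and all small $t$. This is clear in the first case. In the second, there is $\eta>0$ such that $(v-q(v))\cdot\xi(v,y)\leq-\eta$ for all $y$ and all $v$ near $\overline{v}$. Then, for small $t$,
\[
\|w(v,y)-q(v)\|^2\leq r^2-2t\eta+t^2\|\xi(v,y)\|^2\leq r^2.
\]

By compactness, $W$ has a finite Borel partition, with one pair $(\alpha,x)$ for each cell, such that $w$ takes values in $W$ for all $\delta$ close to $1$. Define Borel public strategies with state $v\in W$ as follows. The players play the profile $\alpha$ of the cell containing $v$, and the state moves to $w(v,y)$. For every profile $\alpha'$,
\begin{equation}\label{identity}
(1-\delta)g(\alpha')+\delta E[w(v,\cdot)|\alpha']=v+(1-\delta)\left(u^x(\alpha')-u^x(\alpha)\right).
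\end{equation}
The right side equals $v$ when $\alpha'=\alpha$. Its $i$th coordinate is at most $v_i$ when only player $i$ deviates. Iterating, and using the boundedness of $W$, we see that the strategies yield $v$ from state $v$ and that no strategy of player $i$ yields more than $v_i$. Hence $P\subseteq W\subseteq E(\delta)$.
\end{proof}

\end{document}
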